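\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[The critical rate in the $p$-adic Littlewood problem]{Spectral gap and the critical rate in $p$-adic Littlewood-type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Einsiedler and Kleinbock proved that the $p$-adic Littlewood conjecture holds outside a set of dimension zero. We show that $\liminf q\log q\,|q|_p\langle qu\rangle$ is finite outside such a set, and prove the same for their problem on pairs in $\RR\times\QQ_p$. For monotone weights depending on both $q$ and $|q|_p$ we obtain an exact criterion: the exceptional set has Hausdorff dimension zero or one according as an explicit sum is unbounded or bounded. The proof replaces measure rigidity by a uniform spectral gap on $\SL(2,\ZZ_p)$.
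\end{abstract}

\maketitle

\section{Introduction}

\subsection{The conjecture and our main theorems}
Fix a prime $p$, and let $\langle x\rangle$ be the distance from $x\in\RR$ to $\ZZ$. For a badly approximable number $u$ the product $q\langle qu\rangle$ stays away from zero. De~Mathan and Teuli\'e \cite{MT} conjectured that the factor $|q|_p$ always removes this obstruction:
\begin{equation}\label{e:MT}
\liminf_{q\to\infty}\,q\cdot|q|_p\cdot\langle qu\rangle=0\quad\text{for all }u\in\RR.
\end{equation}
Einsiedler and Kleinbock \cite{EK} showed that the exceptions form a countable union of sets of box dimension zero. Their main theorem gives the same conclusion when $|q|_p\langle qu\rangle$ is replaced by $|qu-q_0|\cdot|qv-q_0|_p$, for any fixed $v\in\QQ_p$.

We determine how far \eqref{e:MT} can be strengthened while the exceptional set keeps dimension zero.

\begin{theorem}\label{t:log}
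Outside a set of packing dimension zero, and hence of Hausdorff dimension zero, every $u\in\RR$ satisfies
\begin{equation}\label{e:log}
\liminf_{q\to\infty}\,q\log q\cdot|q|_p\cdot\langle qu\rangle<\infty.
\end{equation}
\end{theorem}

In the next two theorems $q_0$ denotes an integer nearest to $qu$.

\begin{theorem}\label{t:pairs}
Outside a set of packing dimension zero, every pair $(u,v)\in\RR\times\QQ_p$ satisfies
\[
\liminf_{q\to\infty}\,q\log q\cdot|qu-q_0|\cdot|qv-q_0|_p<\infty.
\]
\end{theorem}

The factor $\log q$ is optimal in Theorem \ref{t:log}, by the following zero-one law. A \emph{weight} is a function $F\colon[1,\infty)\times\ZZ_{\ge0}\to[1,\infty)$ which is non-decreasing in each variable and satisfies $F(q,n+1)\le pF(q,n)$. Put $F(q,n)=F(q,0)$ for $n<0$, write $\ord$ for the $p$-adic valuation, and let
\[
\Sigma_F(Q)=\sum_{0\le n\le\log Q}\frac1{F(Q,n)}.
\]

\begin{theorem}\label{t:main}
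Let $F$ be a weight.
\begin{enumerate}
\item[(a)] Suppose $\Sigma_F$ is unbounded. Then every $u\in\RR$ outside a set of Hausdorff dimension zero satisfies
\begin{equation}\label{e:F}
\liminf_{q\to\infty}\,F(q,\ord q)\cdot q\cdot|q|_p\cdot\langle qu\rangle=0
\end{equation}
and, for all $v\in\QQ_p$ simultaneously,
\begin{equation}\label{e:Fv}
\liminf_{q\to\infty}\,F\big(q,\ord(qv-q_0)\big)\cdot q\cdot|qu-q_0|\cdot|qv-q_0|_p=0.
\end{equation}
If $\Sigma_F(Q)\to\infty$, the exceptional set is a countable union of sets of box dimension zero.
\item[(b)] Suppose $\Sigma_F$ is bounded. Then \eqref{e:F} fails on a set of Hausdorff dimension one.
\end{enumerate}
\end{theorem}

The product in \eqref{e:Fv} is understood to be zero when $qv=q_0$. The case $F=1$ contains Theorems 1.1 and 1.2 of \cite{EK}. In the following examples the exceptions to \eqref{e:F} have Hausdorff dimension zero under the stated condition, and dimension one otherwise:
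\begin{itemize}
\item for $F=f(q)$, the condition is $\liminf f(q)/\log q=0$;
\item for $F=f(n)$, it is $\sum 1/f(n)=\infty$;
\item for $F\asymp(1+\log q)^a(1+n)^b$ with $a,b\ge0$, it is that $a+b<1$ or $(a,b)=(0,1)$.
\end{itemize}

\subsection{Connection to earlier work}
The proof in \cite{EK} follows the work of Einsiedler, Katok and Lindenstrauss \cite{EKL} on Littlewood's conjecture. It rests on Lindenstrauss' measure classification \cite{Li} and gives no rate. The result for pairs, without the logarithm, is stated in \cite[\S5.4]{EK}; see \cite{EL} for the general classification theorem. Further restrictions on counterexamples to \eqref{e:MT} are given in \cite{BBEK}. A lower bound for the size of the set of counterexamples, should there be any, is given in \cite{BPZ}.

Inequality \eqref{e:log} was proved for quadratic irrationals in \cite{MT}. For Lebesgue almost every $u$ one may insert $(\log q)^2$ in \eqref{e:MT}, by \cite{BHV}. In the other direction, Bugeaud and Moshchevitin \cite{BM} obtained exceptional sets of full dimension in the third example above when $a+b=2$ and $b<1$. Badziahin and Velani \cite{BV} did so for $f(q)=\log q\log\log q$, and predicted that the transition occurs at $\log q$. Our main contribution is the dimension-zero side, up to the transition. Part (b) of Theorem \ref{t:main} is included to show that the criterion is exact.

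\subsection{Method of proof}
An exceptional $u$ gives a geodesic in $\SL(2,\RR)/\SL(2,\ZZ)$ which carries a $p$-adic linear form. We record its segments of length $L$ by a set $B(L)\subset\SL(2,\ZZ)$ of itineraries. The argument has three steps.
\begin{enumerate}
\item[(i)] If $|B(L)|\ge e^{\delta L}$, then averaging over $B(L)$ contracts the high frequencies on $\SL(2,\ZZ_p)$ by $e^{-\beta L}$, where $\beta$ depends \emph{only on $\delta$}.
\item[(ii)] The forms carried by exceptional segments lie in an exponentially sparse set. Proving this uses up a bounded part of the sum $\Sigma_F$.
\item[(iii)] By (i) and (ii), few concatenations of itineraries are again itineraries. So $L^{-1}\log|B(L)|$ drops by $\beta/2$ at a larger scale. If $\Sigma_F$ is large, this can be repeated until that quantity is at most $\delta$.
\end{enumerate}
The dynamical reformulation is in \S\ref{s:dyn}, the spectral gap in \S\ref{s:gap}, and the counting in \S\ref{s:count}. The theorems are deduced in \S\ref{s:concl}.

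\section{Dynamical form of conditions \eqref{e:F} and \eqref{e:Fv}}\label{s:dyn}

\subsection{Lattices and $p$-adic forms}
Let $G=\SL(2,\RR)$ and $\Gamma=\SL(2,\ZZ)$. Let $X=G/\Gamma$ be the space of unimodular lattices in $\RR^2$, with its invariant probability measure $m_X$. Put
\[
a_t=\begin{pmatrix}e^{-t}&0\\0&e^t\end{pmatrix},\qquad h_u=\begin{pmatrix}1&0\\u&1\end{pmatrix}.
\]
We use the Euclidean norm and its operator norm, so that $\|g^{-1}\|=\|g\|$ on $G$. All constants may depend on $p$. Three elementary facts will be used freely.
\begin{itemize}
\item A symmetric convex set of area $A$ contains $O(1+A)$ primitive vectors of any $\Lambda\in X$.
\item The group $\Gamma$ has $O(Y^2)$ elements of norm at most $Y$.
\item If $\Lambda\in X$ has no nonzero vector shorter than $r$, then $\Lambda=g\ZZ^2$ with $\|g\|\le2/r$.
\end{itemize}

A \emph{form} is a row vector $\xi\in\ZZ_p^2$ not divisible by $p$. It defines sublattices
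\[
\Delta_n(\xi)=\{z\in\ZZ^2:\ p^n\mid\xi z\}
\]
of index $p^n$. Given $\psi\colon\{0,\dots,N\}\to(0,1]$, $g\in G$ and a form $\xi$, we call $(g,\xi)$ \emph{$\psi$-good} if
\begin{equation}\label{e:good}
\|gz\|^2\ge\psi(n)p^n\quad\text{for all nonzero }z\in\Delta_n(\xi)
\end{equation}
for every $n\le N$. This property is preserved by $(g,\xi)\mapsto(g\gamma,\xi\gamma)$, $\gamma\in\Gamma$.

\subsection{Exceptions give good trajectories}
For a weight $F$ and $0<c\le1/2$, let $E(F,c)$ be the set of pairs $(u,\xi)$, with $u\in[0,1]$ and $\xi$ a form, such that
\[
|q|\cdot|qu-q_0|\cdot F(|q|,n)\ge p^n
\]
whenever $n\ge0$, $0\ne(q,-q_0)^T\in\Delta_n(\xi)$ and $|qu-q_0|<c$.

\begin{lemma}\label{l:reduce}
Let $u$ be irrational. Suppose the lower limit in \eqref{e:F} exceeds $1$, or that in \eqref{e:Fv} exceeds $\max(1,|v|_p)$. Then $(u-\lfloor u\rfloor,\xi)\in E(F,c)$ for all small $c$. Here $\xi=(1,0)$ in the first case, and $\xi$ is a form proportional to $(v-\lfloor u\rfloor,1)$ in the second.
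\end{lemma}

\begin{proof}
Subtracting the same integer from $u$ and $v$, we may assume $u\in[0,1]$. Let $z=(q,-q_0)^T\neq0$. For small $c$, the inequality $|qu-q_0|<c$ forces $|q|$ to be large and $\xi z$ to be nonzero. The hypothesis and the monotonicity of $F$ then give the required inequality for $n=\ord\xi z$. It follows for smaller $n$, since $p^{-n}F(|q|,n)$ is non-increasing in $n$.
\end{proof}

\begin{lemma}\label{l:dani}
Let $(u,\xi)\in E(F,c)$, and suppose $p^{N/2}\le ce^t$ and $e^tp^{N/2}\le Q$. Then $(a_th_u,\xi)$ is $\psi_0$-good, where $\psi_0(n)=1/F(Q,n)$ for $0\le n\le N$.
\end{lemma}

\begin{proof}
If $z=(q,-q_0)^T$ violates \eqref{e:good}, then $|q|\le Q$ and $|qu-q_0|<c$. Moreover $|q|\cdot|qu-q_0|\le\|a_th_uz\|^2<p^n/F(Q,n)$. This contradicts the definition of $E(F,c)$.
\end{proof}

Call $\psi$ \emph{admissible} if it is non-increasing and $\psi(n)\le1/(n+1)$. Every non-increasing $\psi_0\colon\{0,\dots,N\}\to(0,1]$ majorizes an admissible $\psi$ with
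\begin{equation}\label{e:adm}
\sum_n\psi(n)\ge\frac12\log\Big(1+\sum_n\psi_0(n)\Big).
\end{equation}
Indeed, let $s_n=1+\sum_{i\le n}\psi_0(i)$ and $s_{-1}=1$. Then $\psi(n)=\psi_0(n)/s_n$ is admissible and is at least $\frac12\log(s_n/s_{n-1})$.

\section{A uniform spectral gap on $\SL(2,\ZZ_p)$}\label{s:gap}

Let $K=\SL(2,\ZZ_p)$ and $K_n=\SL(2,\ZZ/p^n\ZZ)$. Let $V_n\subset L^2(K)$ be the orthogonal complement of $L^2(K_{n-1})$ in $L^2(K_n)$. The group $\Gamma$ acts by right translation on $L^2(K)$ and on $\ell^2(\Gamma)$. Denote these representations by $\rho$ and $\lambda$.

\begin{theorem}\label{t:gap}
For every $\alpha\in(0,1]$ there are $\beta\in(0,1]$ and $C_0\ge1$ with the following property. Let $Z\ge2$, and let $\sigma$ be a probability measure on $\{\gamma\in\Gamma:\|\gamma\|\le Z\}$ with $\|\lambda(\sigma)\|\le Z^{-\alpha}$. Then
\[
\|\rho(\sigma)|_{V_n}\|\le Z^{-\beta}\quad\text{for all }n\ge C_0\log Z.
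\]
\end{theorem}

For a fixed measure, spectral gaps on $K$ are due to Bourgain and Gamburd \cite{BG}, Bourgain and Varj\'u \cite{BVa}, and Salehi Golsefidy \cite{SG1}. Gaps restricted to high frequencies appear in \cite{BISG}. We need constants independent of $\sigma$, so we give a proof. It follows the Bourgain--Gamburd scheme, and uses small integer matrices and congruence layers in the manner of \cite{BVa}.

\subsection{Sums and products}
For $A\subset\ZZ_p$, let $|A|_i$ be the number of residues of $A$ modulo $p^i$. Let $A^{[k]}$ be the set of sums of at most $k$ terms, each of which is, up to sign, a product of at most $k$ elements of $A$. Results of the following type are known \cite{BG,SG2}. The short proof below adapts the ratio set argument of Guth, Katz and Zahl \cite{GKZ}.

\begin{lemma}\label{l:sp}
For every $\kappa>0$ there is $r\in\NN$ with the following property. If $m\ge r$ and $|A|_i\ge p^{\kappa i}$ for all integers $i\in[m/r,m]$, then $|A^{[r]}|_m\ge p^{0.99m}$.
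\end{lemma}

\begin{proof}
Let $B=A^{[k]}$ and $0<j<i$, and assume $|A|_j\ge2$. We claim that, for some $k'$ depending only on $k$,
\begin{equation}\label{e:dich}
|A^{[k']}|_i\ge p^{i-3j}\quad\text{or}\quad|A^{[k']}|_{i+w}\ge|B|_i\,|B|_w\,|A|_j\ \text{ for some }0\le w<j.
\end{equation}
Let $S\subset A$ be a set of representatives of $A$ modulo $p^j$. Consider those ratios $(b-b')/d$ which lie in $\ZZ_p$, where $b,b'\in B$ and $0\ne d\in S-S$. One of them is $0$. Modulo $p^{i-j}$, each is determined by $d$ and by $b-b'$ modulo $p^i$. If they represent all residues modulo $p^{i-j}$, the first alternative follows.

Otherwise there is such a ratio $x=(b-b')/d$ for which the residue of $x+1$ is not represented. Let $b_1$ run over representatives of $B$ modulo $p^i$, and let $s_1\in S$. The numbers $b_1+(x+1)s_1$ are distinct modulo $p^i$, since a coincidence would represent $x+1$. Multiplying by $d$ gives $|B|_i|A|_j$ elements of $p^w\ZZ_p$, where $w=\ord d<j$, which are distinct modulo $p^{i+w}$. Adding representatives of $B$ modulo $p^w$ gives the second alternative.

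Now suppose that for each $r$ there is a counterexample $(A_r,m_r)$ to the lemma. Along a subsequence, for every $k$ the functions
\[
x\mapsto m_r^{-1}\log_p|A_r^{[k]}|_{\lfloor xm_r\rfloor}
\]
converge uniformly on $[0,1]$ to a $1$-Lipschitz function $f_k$. These increase uniformly to a function $f$ with $f(0)=0$, $f(x)\ge\kappa x$ and $f(1)\le0.99$. If $0<y<x$ and $x+y\le1$, then \eqref{e:dich} gives
\[
f(x)\ge x-3y\quad\text{or}\quad f(x+w)\ge f(x)+f(w)+\kappa y\ \text{ for some }w\in[0,y].
\]
In the second case $w>0$.

Put $s=\inf_{x>0}f(x)/x<1$ and $s'=\min(1,s+\kappa)>s$. Whenever $0<x<1$ and $f(x)<x$, there are arbitrarily small $w>0$ with $f(x+w)\ge f(x)+s'w$. Thus the continuous function $f(x)-s'x$ is non-decreasing on every interval on which it is negative. Since it vanishes at $0$, it is never negative. This contradicts the definition of $s$.
\end{proof}

\subsection{Growth modulo $p^n$}
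The principal congruence subgroup $\Gamma(3)$ is free and has index $24$ in $\Gamma$. All its traces are congruent to $2$ modulo $3$.

\begin{lemma}\label{l:growth}
For every $\alpha\in(0,1]$ there are $\epsilon>0$ and $r\in\NN$ such that the following holds for $n\ge r$. Let $\cH\subset\Gamma(3)$ be symmetric and contain $1$. Suppose that for each $Y\in[p^{\epsilon n},p^n]$ the set $\cH_Y=\{\gamma\in\cH:\|\gamma\|\le Y\}$ has at least $Y^\alpha$ elements, two of which do not commute. Then the image of $\cH^r$ in $K_n$ has at least $p^{5n/2}$ elements.
\end{lemma}

\begin{proof}
Implied constants may depend on $\alpha$. We take $\epsilon$ small and then $n$ large. Call an endomorphism of $\fg=\mathfrak{sl}(2,\ZZ)$ \emph{short} if it is a sum of $O(1)$ terms $\pm\Ad\gamma$ with $\gamma\in\cH^{O(1)}$.

\emph{Step 1: short scalars.} By the Cayley--Hamilton theorem,
\[
D_g:=\Ad g-\Ad g^{-1}=\tr(g)\ad g.
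\]
On $\mathfrak{sl}_2$, the alternating sum of the six products of $\ad x$, $\ad y$, $\ad z$ is the scalar $4\tr([x,y]z)$. Indeed, both sides are alternating and trilinear, and on the standard basis the sum is the Casimir operator, which acts by $8$. Hence for $a,b,g\in\cH^2$, multiplication by the integer
\[
\tau(a,b,g)=2\tr(a)\tr(b)\tr\big((ab-ba)(g^2-g^{-2})\big)
\]
is short. Let $A$ be the set of these integers. We count them as Helfgott counts traces in \cite{He}.

Take non-commuting $a_1,a_2\in\cH_Y$ and put $a_3=a_1a_2$. Since $a_1,a_2$ generate a non-abelian free group, they have no common eigenvector. So $1,a_1,a_2,a_3$ span $M_2(\QQ)$, and the brackets $[a_j,a_k]$, $j<k$, form a basis of $\fg\otimes\QQ$. The three numbers $\tau(a_j,a_k,g)$ therefore determine $g^2-g^{-2}$. Its determinant is $4-(\tr g^2)^2$, and the sign of $\tr g^2$ is fixed modulo $3$. So they determine $g^2$, and hence $g\in\Gamma(3)$.

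One of the three numbers thus takes at least $Y^{\alpha/3}$ values on $\cH_Y$, all of size $O(Y^8)$. Choosing $Y=p^{i/9}$ gives $|A|_i\ge p^{\alpha i/27}$ for $9\epsilon n\le i\le n$.

Put $m=\lfloor\alpha n/1000\rfloor$. Lemma \ref{l:sp} provides a set $A'$ of short scalars with $|A'|_m\ge p^{0.99m}$. By the pigeonhole principle, $A'-A'$ contains some $\tau_0$ whose valuation $w$ satisfies $0.98m\le w<m$.

\emph{Step 2: three directions.} Now choose the $a_j$ with $Y=p^{\epsilon n}$. On $\mathfrak{sl}_2$ we have
\[
[x,[y,z]]=2\tr(xy)z-2\tr(xz)y.
\]
The map $E\mapsto\tr(E)\,\mathrm{Id}-E$ is invertible on $3\times3$ matrices, so the nine operators $D_{a_j}D_{a_k}$ are linearly independent. They are integral and of size $p^{O(\epsilon n)}$. Their $\ZZ_p$-span therefore contains $p^s\operatorname{End}(\fg\otimes\ZZ_p)$ for some $s\le0.01m$.

If $x\in\fg\smallsetminus p\fg$, then by Nakayama's lemma three of the vectors $D_{a_j}D_{a_k}x$ span a $\ZZ_p$-module containing $p^s\fg$. Combine them with coefficients in $A'$. This shows that the images of $x$ under short endomorphisms occupy at least
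\begin{equation}\label{e:layer}
|A'|_w^3\,p^{-3s}\ge p^{3(w-0.02m)}\ge p^{2.9w}
\end{equation}
classes modulo $p^w$.

\emph{Step 3: congruence layers.} The \emph{level} of $\gamma\neq1$ is the largest $l$ with $\gamma\in\Gamma(p^l)$. For $l\ge m$, the map $\gamma\mapsto p^{-l}(\gamma-1)$ is a homomorphism $\Gamma(p^l)\to\fg/p^m\fg$ which commutes with conjugation. Suppose $\cH^{O(1)}$ contains an element of level $l\ge m$. Applying $\tau_0$ produces an element of $\cH^{O(1)}$ of level $l+w$. Also, by \eqref{e:layer}, $\cH^{O(1)}$ meets at least $p^{2.9w}$ cosets in $\Gamma(p^l)/\Gamma(p^{l+w})$.

For $Y=p^{4m/\alpha}$, two elements of $\cH_Y$ agree modulo $p^m$. Their quotient has norm at most $Y^2$, so its level $l_0$ lies in $[m,n/100]$. The intervals $[l_0+iw,l_0+(i+1)w]$ contained in $[l_0,n]$ are $O(1)$ in number and have total length at least $0.98n$. Multiplying coset representatives from these layers gives at least $p^{2.9\cdot0.98n}\geq p^{5n/2}$ distinct elements of $K_n$.
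\end{proof}

\subsection{Proof of Theorem \ref{t:gap}}
We use the weighted Balog--Szemer\'edi--Gowers lemma \cite[Lemma 1.4.1]{Tao}. Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_2\ge\|\nu\|_2/D$, where $D\ge2$. The lemma gives an element $x$ and a symmetric set $H\ni1$ such that
\[
|H|\le D^{O(1)}\|\nu\|_2^{-2},\qquad\nu(xH)\ge D^{-O(1)},
\]
and $H^2$ is covered by $D^{O(1)}$ translates of $H$. The implied constants are absolute.

Replacing $\sigma$ by $\check\sigma*\sigma$ and $Z$ by $Z^2$, we may assume that $\sigma$ is symmetric. Let $\epsilon,r$ be given by Lemma \ref{l:growth} for $\alpha/6$. We will choose $\eta$ small, then $\beta$ small and $C_0$ large, all in terms of $\alpha$. Put $Q=p^n$, and let $\sigma_k$ be the image of $\sigma^{*k}$ in $K_n$. Suppose that $\rho(\sigma)$ has an eigenvalue on $V_n$ of modulus greater than $Z^{-\beta}$.

We first apply the multiplicity argument of Sarnak and Xue \cite{SX}. The eigenspace is a representation of $K_n$ under left translation, and it does not factor through $K_{n-1}$. The kernel of $K_n\to K_{n-1}$ is generated by conjugates of $h_1^{p^{n-1}}$. So $h_1$ has an eigenvalue $\zeta$ of order $Q$ on this space. Conjugating by diagonal matrices gives the eigenvalues $\zeta^{t^2}$ for all units $t$. The space thus has dimension at least $Q/8$. Taking the trace of $\rho(\sigma)^{2k}$ on $L^2(K_n)$, we obtain
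\begin{equation}\label{e:trace}
\|\sigma_k\|_2^{-2}\le8Q^2Z^{2\beta k}.
\end{equation}

Since $Q^{-3/2}\le\|\sigma_k\|_2\le1$, there is $k=2^i\lceil\log Q/\log Z\rceil$ with $0\le i\le2/\eta$ and $\|\sigma_{2k}\|_2\ge Q^{-\eta}\|\sigma_k\|_2$. Let $H$ be the set obtained from $\nu=\sigma_k$ and $D=Q^\eta$. For small $\eta$ and $\beta$, \eqref{e:trace} gives
\begin{equation}\label{e:small}
|H^{2r}|\le 8Q^{2+O(r\eta)}Z^{2\beta k}<Q^{5/2}.
\end{equation}

Let $\cH$ be the preimage of $H^2$ in $\Gamma(3)$, and let $Y\in[Q^\epsilon,Q]$. As $C_0$ is large, there is $j\le k$ with $Y^{1/3}\le Z^j\le Y^{1/2}$. Since $\sigma_k=\sigma_{k-j}*\sigma_j$, some translate $yH$ has $\sigma_j$-measure at least $Q^{-O(\eta)}$. Hence there is a set $B\subset\operatorname{supp}\sigma^{*j}$ which lies in one coset of $\Gamma(3)$, reduces into $yH$, and satisfies
\[
\sigma^{*j}(B)\ge Q^{-O(\eta)}/24\ge Y^{-\alpha/6}.
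\]
By amenability, every coset of an abelian subgroup has $\sigma^{*j}$-measure at most $\|\lambda(\sigma)\|^j\le Y^{-\alpha/3}$. So $B$ lies in no such coset, and $|B|\ge Y^{\alpha/6}$. For $b\in B$ we have $b^{-1}B\subset\cH_Y$. Lemma \ref{l:growth} therefore applies to $\cH$ and contradicts \eqref{e:small}.\qed

\section{The number of itineraries of good trajectories}\label{s:count}

Let $\psi\colon\{0,\dots,N\}\to(0,1]$ be admissible and put $R=2\psi(0)^{-1/2}$. If $(g,\xi)$ is $\psi$-good, then $\|g\gamma\|\le R$ for some $\gamma\in\Gamma$. For $L\in\NN$, let $B(L)$ be the set of $\gamma\in\Gamma$ for which there is a pair $(g,\xi)$ with
\begin{equation}\label{e:B}
\|g\|\le R,\quad\|a_Lg\gamma\|\le R,\quad(a_tg,\xi)\text{ is $\psi$-good for }0\le t\le L.
\end{equation}
Such $\gamma$ has norm at most $R^2e^L$. Cutting a trajectory at the multiples of $L$ shows that $B(kL)\subset B(L)^k$.

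\begin{proposition}\label{p:count}
For every $\delta\in(0,1)$ there is $S$ with the following property. If $\psi$ is admissible and $\sum_{n\le N}\psi(n)\ge S$, then there is $L\le N$ with $R\le e^{\delta L}$ and $|B(L)|\le e^{\delta L}$.
\end{proposition}

It is essential that $S$ does not depend on $\psi(0)$, because our exceptional numbers need not be badly approximable. We need two lemmas. The first is a version of Haagerup's inequality \cite{Ha}.

\begin{lemma}\label{l:haagerup}
If $B(L)$ is nonempty and $\sigma$ is the uniform measure on it, then $\|\lambda(\sigma)\|\ll LR^8|B(L)|^{-1/2}$.
\end{lemma}

\begin{proof}
For each $\gamma\in B(L)$ fix $g$ as in \eqref{e:B}. For each integer $s\in[0,L]$ fix a factorization $\gamma=\gamma'\gamma''$ with $\|a_sg\gamma'\|\le R$. Then $\|\gamma'\|\le R^2e^s$ and $\|\gamma''\|\le R^2e^{L-s}$.

Fix a nonzero $z\in\RR^2$. To a pair $(x,x')=(x,x\gamma)$, with $x\in\Gamma$, assign an integer $s\in[0,L]$ minimizing $\|a_sgx^{-1}z\|$, and the element $y=x\gamma'$. By minimality,
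\[
\|y^{-1}z\|\ll R^2e^{-s}\|x^{-1}z\|,\qquad\|y^{-1}z\|\ll R^2e^{-(L-s)}\|x'^{-1}z\|.
\]
Given $x$ and $s$, the rows of $y^{-1}x=\gamma'^{-1}$ are therefore primitive vectors in a fixed symmetric rectangle of area $O(R^4)$. This leaves $O(R^8)$ possibilities for $y$. The same holds given $x'$ and $s$.

Let $\phi,\phi'\in\ell^2(\Gamma)$. At most $|B(L)|$ pairs are assigned a given $(s,y)$. Their contribution to $\sum|\phi(x)\phi'(x')|$ is at most
\[
|B(L)|^{1/2}\Big(\sum|\phi(x)|^2\Big)^{1/2}\Big(\sum|\phi'(x')|^2\Big)^{1/2},
\]
where the sums run over the distinct $x$ and $x'$ occurring in these pairs. Sum over $y$ by the Cauchy--Schwarz inequality, and then over $s$. The total is $O(LR^8|B(L)|^{1/2}\|\phi\|\|\phi'\|)$.
\end{proof}

The second lemma uses two known results. The \emph{neighbours} of $\Lambda\in X$ are its $p+1$ sublattices of index $p$, rescaled by $p^{-1/2}$. The Hecke operator $T_p$, which averages over neighbours, has norm less than $1$ on the functions of mean zero in $L^2(X)$ \cite{GJ,COU}. Also, the lattices which miss a given measurable subset of $\RR^2\smallsetminus\{0\}$ of area $A$ have $m_X$-measure $O(1/A)$ \cite[Thm.~2.2]{AM}.

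\begin{lemma}\label{l:sparse}
Let $\log R\le L\le M\le N'\le N$. Let $U$ be the set of forms $\xi$ for which there is $g$ with $\|g\|\le R$ such that $(a_tg,\xi)$ satisfies \eqref{e:good} for $0\le t\le L$ and $M\le n\le N'$. Then the relative measure of $U$ in each residue class modulo $p^M$ is
\[
\ll\psi(M)^{-2}\exp\Big(14L-c_1L\sum_{n=M}^{N'}\psi(n)\Big),
\]
where $c_1>0$ depends only on $p$.
\end{lemma}

\begin{proof}
For $M\le n\le N'$, let $O_n$ be the set of $\Lambda\in X$ such that $a_t\Lambda$ has a nonzero vector shorter than $\frac12\psi(n)^{1/2}$ for some $t\in[0,L]$. The region swept out by the corresponding disc has area $\gg L\psi(n)$. If $L$ were replaced by a large constant times $1/\psi(n)$, the set would have measure at least $1/2$, by \cite{AM}. That larger set is covered by $O(1/(L\psi(n)))$ translates of $O_n$, since $L\psi(n)\le1$. Hence
\begin{equation}\label{e:hole}
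m_X(O_n)\gg L\psi(n).
\end{equation}

Consider the non-backtracking random walk $\Lambda_M,\Lambda_{M+1},\dots$ along neighbours, started at $\Lambda_M=\Lambda$. Let $\pi(\Lambda)$ be the probability that $\Lambda_n\notin O_n$ for all $M\le n\le N'$. We bound its mean by the expander walk argument of \cite{AKS}.

The walk is a Markov chain on ordered pairs of neighbours, and it preserves their $G$-invariant probability measure. Let $J$ be the flip, and let $\Pi$ be the orthogonal projection onto functions of the second coordinate. The transition operator is $P=DJ$, where $D=\Pi-p^{-1}(1-\Pi)$. On functions of mean zero, $\theta=\|P^2\|=\|DJD\|$ is less than $1$. Otherwise there would be unit vectors $\phi_i$ of mean zero with $(1-\Pi)\phi_i\to0$ and $\|\Pi J\Pi\phi_i\|\to1$, whereas $\Pi J\Pi$ acts as $T_p$.

If $\phi$ vanishes whenever the first coordinate is in $O_n$, then
\[
\|P^2\phi\|^2\le\theta^2\|\phi\|^2+(1-\theta^2)\Big|\int\phi\Big|^2\le\big(1-(1-\theta^2)m_X(O_n)\big)\|\phi\|^2.
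\]
Apply this for each $n\equiv M\pmod2$. By \eqref{e:hole} and the monotonicity of $\psi$,
\begin{equation}\label{e:survive}
\int_X\pi\,dm_X\le\exp\Big(-c_1L\sum_{n=M}^{N'}\psi(n)\Big).
\end{equation}

Now let $\xi$ be uniformly distributed in a class modulo $p^M$. The lattice $\Lambda^*=p^{-M/2}\Delta_M(\xi)$ depends only on the class. For fixed $g$, the lattices $\Lambda_n=p^{-n/2}g\Delta_n(\xi)$ perform the above walk from $g\Lambda^*$, except that one of the $p+1$ first steps is excluded. They avoid the sets $O_n$ with probability at most $2\pi(g\Lambda^*)$.

If $g$ witnesses $\xi\in U$, then the sets $O_n$ are still avoided when $g$ is replaced by $hg$, for any $h\in G$ with $\|h-1\|\le e^{-2L}/4$. Such $h$ have Haar measure $\gg e^{-6L}$. By Fubini's theorem, the relative measure of $U$ is
\[
\ll e^{6L}\int_{\|g\|\le2R}\pi(g\Lambda^*)\,dg.
\]
A lattice $\Lambda$ with $\pi(\Lambda)>0$ lies outside $O_M$, so it has a basis of length $O(\psi(M)^{-1/2})$. Counting the images of this basis shows that its stabilizer has $O(R^8\psi(M)^{-2})$ elements of norm at most $4R^2$. This bounds the number of $g$ in the range of integration with $g\Lambda^*=\Lambda$. The lemma follows from \eqref{e:survive} and $R\le e^L$.
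\end{proof}

\begin{proof}[Proof of Proposition \ref{p:count}]
Let $\beta,C_0$ be given by Theorem \ref{t:gap} for $\alpha=\delta/8$. Let $C$ be large in terms of $\delta$. Starting from $L_0=1$ and $N_0=\lceil C\log R\rceil$, define for $1\le j\le6/\beta+2$:
\begin{itemize}
\item $M_j$, the least integer $\ge CN_{j-1}$ with $\psi(M_j)\ge M_j^{-2}$;
\item $L_j$, the largest multiple of $L_{j-1}$ not exceeding $M_j/(2C_0)$;
\item $N_j$, the least integer with $\sum_{n=M_j}^{N_j}\psi(n)\ge C$.
\end{itemize}
The sum of $\psi$ over $[0,N_0]$ is at most $\psi(0)(N_0+1)\ll C$. Since $\psi(n)\le1/(n+1)$ and $\sum n^{-2}<\infty$, each further stage uses $O(C)$ of the total sum. So if $S$ is large, all these integers exist and are at most $N$. Note that
\[
L_j\ge M_j/(4C_0)\ge CN_{j-1}/(4C_0).
\]
In particular $L_j/\log R$ is as large as we wish.

Put $d_j=L_j^{-1}\log|B(L_j)|$. Then $d_1\le3$. It suffices to show that $d_j>\delta$ implies $d_{j+1}\le d_j-\beta/2$, since then some $d_j$ is at most $\delta$.

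Write $L=L_j$, and let $\sigma$ be uniform on $B(L)$. By Lemma \ref{l:haagerup}, $\|\lambda(\sigma)\|\le e^{-\delta L/4}$. Theorem \ref{t:gap} with $Z=e^{2L}$ shows that $\rho(\sigma)$ has norm at most $e^{-2\beta L}$ on the orthogonal complement of $L^2(K_{M_j})$.

Let $U$ be the set in Lemma \ref{l:sparse} for $M=M_j$ and $N'=N_j$. Let $\chi$ be multiplication by the indicator function of the matrices in $K$ with first row in $U$. As $\psi(M_j)^{-2}\le(4C_0L)^4$ and $C$ is large, $U$ has relative measure at most $e^{-4L}$ in each class modulo $p^{M_j}$. So the projection of $\chi\phi$ to $L^2(K_{M_j})$ has norm at most $e^{-2L}\|\phi\|$. Therefore
\begin{equation}\label{e:norm}
\|\rho(\sigma)\chi\|\le e^{-2\beta L}+e^{-2L}\le e^{-\beta L}.
\end{equation}

Let $L_{j+1}=kL$. Each element of $B(kL)$ is a product $\gamma_1\cdots\gamma_k$ of elements of $B(L)$ such that, for some form $\xi$,
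\[
\xi\gamma_1\cdots\gamma_i\in U\quad\text{for }0\le i<k.
\]
This condition depends only on $\xi$ modulo $p^{N_j}$. Each such sequence $(\gamma_1,\dots,\gamma_{k-1})$ thus contributes at least $p^{-2N_j}|B(L)|^{1-k}$ to $\int_K(\rho(\sigma)\chi)^{k-1}1$. By \eqref{e:norm},
\[
|B(kL)|\le p^{2N_j}|B(L)|^ke^{-(k-1)\beta L}.
\]
Since $L\le N_j\le4C_0kL/C$, this gives $d_{j+1}\le d_j-\beta/2$.
\end{proof}

\section{Conclusion}\label{s:concl}

\subsection{Completion of the proofs of Theorems \ref{t:log} and \ref{t:main}(a)}

\begin{proposition}\label{p:cover}
For every $\delta>0$ there is $S'$ with the following property. Let $F$ be a weight and $0<c\le1/2$. If $T$ is sufficiently large and $\Sigma_F(e^{2T})\ge S'$, then the projection of $E(F,c)$ to $[0,1]$ can be covered by $e^{\delta T}$ intervals of length $e^{-2T}$.
\end{proposition}

\begin{proof}
It suffices to obtain $e^{O(\delta T)}$ intervals for small $\delta$. Put $N=\lfloor\delta T/\log p\rfloor$ and $\psi_0(n)=1/F(e^{2T},n)$. By monotonicity, $\sum_{n\le N}\psi_0(n)\gg\delta S'$. Choose $\psi\le\psi_0$ as in \eqref{e:adm}. For large $S'$, Proposition \ref{p:count} gives $L\le N$ with $R\le e^{\delta L}$ and $|B(L)|\le e^{\delta L}$.

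Let $(u,\xi)\in E(F,c)$. By Lemma \ref{l:dani}, $(a_th_u,\xi)$ is $\psi$-good for $\delta T\le t\le T$. Let $k$ be the largest integer with $t_1=\delta T+kL\le T$. There are $\gamma_0\in\Gamma$ of norm $O(Re^{\delta T})$ and $\gamma_1\in B(kL)$ such that $\|a_{t_1}h_u\gamma_0\gamma_1\|\le R$. The product $\gamma_0\gamma_1$ takes $e^{O(\delta T)}$ values. If $u$ and $u'$ give the same value, then $\|a_{t_1}h_{u-u'}a_{-t_1}\|\le R^2$. So
\[
|u-u'|\le R^2e^{-2t_1}\le e^{-2T+O(\delta T)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
Rational $u$ satisfy \eqref{e:F} and \eqref{e:Fv}. By Lemma \ref{l:reduce}, every exception lies in an integer translate of the projection of $E(kF,1/k)$ for some integer $k\ge2$. If $\Sigma_F$ is unbounded, Proposition \ref{p:cover} shows that these projections have lower box dimension zero, and hence Hausdorff dimension zero. If $\Sigma_F\to\infty$, they have box dimension zero.
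\end{proof}

\begin{proof}[Proof of Theorem \ref{t:log}]
The weight $F_A(q,n)=\max(1,A^{-1}\log q)$ satisfies $\Sigma_{F_A}(Q)\to A$. For every $A$, the exceptions to \eqref{e:log} lie in integer translates of the projections of the sets $E(F_A,1/k)$. Given $\delta>0$, these projections have upper box dimension at most $\delta$ once $A$ is large. So the exceptional set has packing dimension at most $\delta$.
\end{proof}

\subsection{Pairs: proof of Theorem \ref{t:pairs}}
Let $0<\delta<1/100$, and let $A$ be large in terms of $\delta$. By the preceding proof, it suffices to show that the forms occurring in $E(F_A,c)$ define a subset of $\mathbb P^1(\QQ_p)$ of upper box dimension $O(\delta)$. The idea is that the itineraries of a lattice and of a sublattice almost determine the inclusion between them.

For large $T$ put $N=\lfloor T/(2\log p)\rfloor$ and $j=\lfloor T/(10\log p)\rfloor$. Let $(u,\xi)\in E(F_A,c)$. By Lemma \ref{l:dani}, for $T\le t\le5T$ the pair $(a_th_u,\xi)$ is good for the constant function $A/(6T)$ on $\{0,\dots,2N\}$. Apply \eqref{e:adm} and Proposition \ref{p:count} to the restriction of this function to $\{0,\dots,N\}$. Passing to a multiple of the resulting length, we obtain $L\in[T,2T]$ with $|B(L)|\le e^{2\delta T}$, and we have $R\le e^{\delta T}$.

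Choose $\gamma_0\in\Gamma$ so that $g=a_{3T}h_u\gamma_0$ has norm at most $R$. On an interval of values of $u$ of length $e^{-6T}$ there are $O(R^4)$ possible $\gamma_0$. By Proposition \ref{p:cover} there are $e^{O(\delta T)}$ in all. Write $\Delta_j(\xi)=\gamma_0b\ZZ^2$, where the integer matrix $b$ has determinant $p^j$ and $g'=p^{-j/2}gb$ has norm at most $R$. The pairs
\[
(a_tg,\ \xi\gamma_0)\quad\text{and}\quad(a_tg',\ p^{-j}\xi\gamma_0b)
\]
are both $\psi$-good for $|t|\le L$. Hence there are $\gamma_\pm,\gamma'_\pm\in B(L)^{\pm1}$ with $\|a_{\pm L}g\gamma_\pm\|\le R$ and $\|a_{\pm L}g'\gamma'_\pm\|\le R$.

There are at most $e^{8\delta T}$ choices for these four elements. Fix one choice, and one pair $(g,g')$ which gives rise to it. For every $b$ giving rise to the same choice, the matrices $b$ and $\gamma_\pm^{-1}b\gamma'_\pm$ have norm at most $R^2p^{j/2}$. So $x=gbg'^{-1}$ and $a_{\pm L}xa_{\mp L}$ have norm at most $R^4p^{j/2}\le Y$, where $Y=e^{T/10}$. In particular, both off-diagonal entries of $x$ have modulus at most $Ye^{-2T}$.

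The exterior product of three such matrices $b$ is integral and has norm $O(R^6Y^3e^{-2T})<1$. Thus these matrices span a space of dimension at most two. If the dimension is one, there are at most two of them.

Otherwise take independent $b_1,b_2$, with corresponding $x_1,x_2$. Since $\|x_1\wedge x_2\|\gg R^{-4}$, the $2\times2$ determinant $\omega$ formed from their diagonal entries satisfies $|\omega|\gg R^{-4}$. The integral binary quadratic form $\det(y_1b_1+y_2b_2)$ has discriminant $\omega^2+O(Y^4e^{-4T})\ne0$. Let $d$ be a nonzero coordinate of $b_1\wedge b_2$. Every $b$ equals $(y_1b_1+y_2b_2)/d$ for integers $y_1,y_2$ of size $e^{O(T)}$ with
\[
\det(y_1b_1+y_2b_2)=d^2p^j.
\]
By the divisor bound for non-degenerate binary quadratic forms (see \cite[Lemma 3.5]{VW}), this equation has $e^{o(T)}$ such solutions.

Altogether $\Delta_j(\xi)$ takes $e^{O(\delta T)}=p^{O(\delta j)}$ values. It determines the class of $\xi$ in $\mathbb P^1(\QQ_p)$ to within $p^{-j}$, which proves the claim.\qed

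\subsection{Sharpness: proof of Theorem \ref{t:main}(b)}
We use a removal construction in the spirit of \cite{PS,BM,BV}, and estimate the losses by Selberg's theorem \cite{Se}. That theorem says that the nonzero spectrum of the Laplacian on $\Gamma_0(Q)\backslash\mathbb H$ is at least $3/16$. Consequently, averaging over hyperbolic balls of radius $r\ge1$ has norm $O(e^{-r/4})$ on functions of mean zero, uniformly in $Q$. Integrals and norms on these surfaces are taken with respect to normalized area.

Replacing $F$ by $\min(F,1+\log q)$ keeps $\Sigma_F$ bounded, so we assume $F\le1+\log q$. Put $\psi_t(n)=1/F(p^{t/3},n)$. With constants depending on $F$, monotonicity gives
\begin{equation}\label{e:bounded}
\sum_{n\le t}\psi_t(n)\ll1,\qquad\psi_t(n)\ll\frac1{n+1}\quad(n\le t).
\end{equation}

Fix a large integer $\ell$ and a small $\epsilon>0$. For $t\in\ell\ZZ_{\ge0}$, a \emph{$t$-interval} is an interval $I=[jp^{-t},(j+1)p^{-t}]$ with $j\in\ZZ$. Its \emph{box} is
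\[
\hat I=\{x+iy:x\in I,\ p^{-t}\le y\le p^{1-t}\}\subset\mathbb H.
\]
All boxes are isometric. Let $\hgt(z)=\max_{\gamma\in\Gamma}\operatorname{Im}\gamma z$. For $0\le n\le t$, call $I$ \emph{$n$-bad} if $\hgt(p^nz)>1/(\epsilon\psi_t(n))$ for some $z\in\hat I$. Call it \emph{bad} if it is $n$-bad for some such $n$. Let $W$ be the set of $u\in[0,1]$ which, for every $t\in\ell\NN$, lie in a $t$-interval that is not bad.

\emph{Every $u\in W$ fails \eqref{e:F}.} Write $q=p^nq'$ with $n=\ord q$, and put $f=F(q,n)$. Let $t$ be the least multiple of $\ell$ with $q'^2p^{n-t}\le\epsilon/(2f)$. Then $t>n$, and $p^t\le q^3$ for large $q$. The height bound at $z=u+ip^{-t}$ gives
\[
\langle qu\rangle^2p^{t-n}+q'^2p^{n-t}\ge\epsilon\psi_t(n)\ge\epsilon/f.
\]
By the minimality of $t$, it follows that $fq'\langle qu\rangle\ge\frac12\epsilon p^{-\ell/2}$.

\begin{lemma}\label{l:remove}
Let $\ell$ be large, $\epsilon$ small and $t\in\ell\NN$. Let $[0,1]=S_0\supset S_\ell\supset\dots\supset S_{t-\ell}$, where $S_s$ is a union of $s$-intervals of total length $|S_s|\ge\frac12|S_{s-\ell}|$. Then the bad $t$-intervals cover at most a quarter of $S_{t-\ell}$.
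\end{lemma}

\begin{proof}
Put $S_s=[0,1]$ for $s<0$. Divide $\{0,\dots,t\}$ into blocks $[n_0,n_1]$, where
\[
n_0=\max(0,t-2D+2),\qquad n_1=t-D+1,
\]
and $D\le t+1$ runs over the powers of two. Fix a block and put $Q=p^{n_1-n_0}$. Let $\phi$ be a function on $\RR$ which is constant inside each $s$-interval. Say that a function $\Phi\ge0$ on $\Gamma_0(Q)\backslash\mathbb H$ \emph{dominates} $\phi$ if $\phi|_I\le\Phi(p^{n_0}z)$ for every $s$-interval $I$ and every $z\in\hat I$.

Let $\phi_0$ be the indicator function of the $t$-intervals which are $n$-bad for some $n$ in the block. Boxes have bounded diameter, and $\{z:\hgt(p^{n-n_0}z)>h\}$ has normalized area $O(1/h)$. So by \eqref{e:bounded}, $\phi_0$ is dominated by an indicator function $\Phi_0$ with
\[
\|\Phi_0\|_2^2\ll\epsilon\sum_{n=n_0}^{n_1}\psi_t(n)\ll\epsilon D/t.
\]

Let $I$ be an $(s-\ell)$-interval. The boxes of the $s$-intervals inside $I$ lie within distance $r=\ell\log p+O(1)$ of every point of $\hat I$. Their total area is comparable to that of a ball of radius $r$. Write $\mathcal A$ for averaging over such balls, and $\mathcal E$ for averaging over $(s-\ell)$-intervals. If $\Phi$ dominates $\phi$, it follows that $C_1\mathcal A\Phi$ dominates $\mathcal E\phi$, with $C_1$ independent of $\ell$. Define
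\[
b_k=C_1\int\Phi_k,\qquad\phi_{k+1}=(\mathcal E\phi_k-b_k)_+,\qquad\Phi_{k+1}=(C_1\mathcal A\Phi_k-b_k)_+.
\]
Then $\Phi_k$ dominates $\phi_k$ on $(t-k\ell)$-intervals. For large $\ell$, Selberg's theorem gives $\|\Phi_k\|_2\le8^{-k}\|\Phi_0\|_2$.

We stop at $m=\lfloor(D-1)/\ell\rfloor$, so that $t-m\ell\ge n_1$. Repeated use of $\mathcal E\phi_k\le b_k+\phi_{k+1}$ and of the nesting of the sets $S_s$ yields
\begin{equation}\label{e:loss}
\int_{S_{t-\ell}}\phi_0\le\sum_{k<m}b_k|S_{t-(k+1)\ell}|+\int_{S_{t-(2m+2)\ell}}\phi_m.
\end{equation}

The function $\phi_m$ has period $p^{-n_0}$, and $S_{t-(2m+2)\ell}$ is a union of whole periods. After scaling by $p^{n_0}$, the boxes over one period tile the strip $[0,1]\times[y,py]$, where $y=p^{n_0-t+m\ell}\le1/Q$. This strip has area $\asymp1/y$. It covers each point $z$ of $\Gamma_0(Q)\backslash\mathbb H$ at most $O(1/(Qy))$ times, as one sees by counting primitive vectors of $Qz\ZZ+\ZZ$ of squared length at most $\operatorname{Im}z/y$. The surface has area $O(Q)$. Hence the mean of $\phi_m$ over a period is $O(\|\Phi_m\|_1)$.

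The right side of \eqref{e:loss} is therefore
\[
\ll\Big(\sum_k2^k8^{-k}+4^m8^{-m}\Big)\|\Phi_0\|_2\,|S_{t-\ell}|\ll(\epsilon D/t)^{1/2}|S_{t-\ell}|.
\]
Summing over $D$ gives $O(\epsilon^{1/2})|S_{t-\ell}|$.
\end{proof}

Let $d=1-\log2/(\ell\log p)$, and suppose that $W$ has $d$-dimensional Hausdorff measure zero. Cover $W$ by open intervals whose lengths have a very small sum of $d$-th powers. For each of them, choose $t\in\ell\NN$ with $p^{-t}$ comparable to its length, and mark all the $t$-intervals which meet it. We can arrange that $\sum|I|^d\le1/4$ over the marked intervals. The marked $t$-intervals then have total length at most $2^{-t/\ell}/4$.

Starting from $S_0=[0,1]$, let $S_t$ be the union of the $t$-intervals in $S_{t-\ell}$ which are neither bad nor marked. By Lemma \ref{l:remove} and induction, $|S_t|\ge\frac12|S_{t-\ell}|$ for all $t$. So $\bigcap S_t$ is nonempty. It lies in $W$ and misses the cover, which is a contradiction. Thus $W$ has Hausdorff dimension at least $d$. Letting $\ell\to\infty$ proves the theorem.\qed

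\subsection{What remains open}
Conjecture \eqref{e:MT} itself is not settled here. Neither is the stronger prediction of \cite{BV} that there are no exceptions for the weights $(\log q)^a$ with $a<1$. Our method needs exponentially many itineraries, and gives no information when their number is subexponential. We have also treated only one prime. Extending the method to general pseudo-absolute values would require a version of Theorem \ref{t:gap} for composite moduli.

\end{document}
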